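\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar\partial}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp dimension for the CR Yamabe problem]{The Sharp Dimension for Compactness in the CR Yamabe Problem}
\author{Claude}
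\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which the CR analogue of Schoen's compactness conjecture is true. On a closed strictly pseudoconvex CR manifold of real dimension between $5$ and $25$, with positive CR Yamabe constant and different from the standard sphere, the positive solutions of the CR Yamabe equation and of its subcritical approximations form a compact set. Nothing is assumed about the mass or the Chern tensor. In every odd dimension at least $27$, compactness fails on a smooth strictly convex hypersurface close to the sphere. The proof writes the Pohozaev quadratic form, for jets of all orders, as a sum over the edges of the lattice of bidegrees of spherical harmonics.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold with positive Yamabe constant, not conformal to the round sphere. Schoen conjectured that the conformal metrics of scalar curvature one form a compact set. The answer depends on the dimension. After work in low dimensions (see \cite{LZ,Dr,M}), Khuri, Marques and Schoen \cite{KMS} proved the conjecture up to dimension $24$, given the positive mass theorem. Brendle \cite{Br} and Brendle and Marques \cite{BM} disproved it from dimension $25$ on.

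Now let $(M,J,\theta)$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n+1$, with Webster curvature $R$ and conformal sub-Laplacian
$$L=-\Big(2+\frac2n\Big)\Delta_b+R .$$
Put $p_*=1+\frac2n$ and
$$\mathcal M_p=\{u\in C^\infty(M):u>0,\ Lu=u^p\}.$$
The contact form $u^{2/n}\theta$ has Webster curvature one exactly when $u\in\mathcal M_{p_*}$. If the CR Yamabe constant is positive, such a $u$ exists by the work of Jerison and Lee \cite{JL1,JL2,JL3}, Gamara \cite{Ga}, and Gamara and Yacoub \cite{GY}. The \emph{CR compactness conjecture} says that $\mathcal M_{p_*}$ is compact unless $M$ is the standard sphere.

For $n=1$, Afeltra \cite{A} proved compactness when the mass is positive at every point. By \cite{CMY,Ta} this covers the embeddable manifolds other than the sphere. Without embeddability there is a counterexample, due to Afeltra and Pinamonti \cite{AP}. For $n=2$, Afeltra, Ho and Pinamonti \cite{AHP} proved compactness under the same hypothesis on the mass. They also found blowing-up solutions on $S^3$ which are invariant under an involution. In higher dimensions, Ahmedou, Tang, Wang and Zhang proved compactness under nonvanishing conditions on the Chern tensor $S$. Their results include the following.

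\begin{theorem}[Theorems 1.2 and 1.3 in \cite{ATWZ}]
If $4\le n\le34$ and $|S|+|\nabla_bS|+|\nabla_b^2S|>0$ everywhere, then $\mathcal M_{p_*}$ is compact. For each $n\ge35$ there is a CR structure on $S^{2n+1}$ satisfying this condition for which $\mathcal M_{p_*}$ is not compact.
\end{theorem}

This leaves open the dimension at which the conjecture itself stops being true. We show that it is true for $n\le 12$ and false for $n\geq 13$.

\begin{theorem}\label{thmC}
Let $2\le n\le12$. Let $(M,J,\theta)$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n+1$ with positive CR Yamabe constant, not CR equivalent to the standard sphere. For every $\epsilon>0$ and $k\in\mathbb N$ there is $C$ such that
$$C^{-1}\le u\le C,\qquad \|u\|_{C^k(M)}\le C$$
for all $u\in\bigcup_{1+\epsilon\le p\le p_*}\mathcal M_p$.
\end{theorem}

\begin{theorem}\label{thmN}
Let $n\ge13$. There are smooth strictly convex hypersurfaces $M\subset\C^n\times\C$, arbitrarily close to the unit sphere in $C^\infty$ and not CR equivalent to it, which have positive CR Yamabe constant and carry a sequence $u_k\in\mathcal M_{p_*}$ with $\max u_k\to\infty$. The hypersurface, the contact form and all the $u_k$ are invariant under $(\zeta',\zeta)\mapsto(-\zeta',\zeta)$.
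\end{theorem}

Embeddability is automatic for $n\ge2$ \cite{BdM}. Together with \cite{A}, we obtain:

\begin{cor}
The CR compactness conjecture holds for all embeddable manifolds of dimension $2n+1$ if and only if $2n+1\le25$.
\end{cor}

As in \cite{KMS,Br,BM}, the answer is decided by the sign of a quadratic form on the jets of the structure at a blow-up point. In \cite{ATWZ} this form is studied for graphing functions of weight at most $6$. Here all weights up to $n+2$ are needed. We do not try to solve the linearized equation, as is done in \cite{KMS}. We pass instead to the sphere, where the second variation is diagonal in the spaces $H_{p,q}$ of spherical harmonics and dilations couple only neighbouring bidegrees. The form becomes a sum $\sum c_e\Phi(e_-)\Phi(e_+)$ over the edges of a lattice, with explicit weights $c_e>0$ and a polynomial $\Phi$. A one-dimensional comparison lemma proves positivity for $n\le 12$, except on one space of dimension $15$ when $n=12$. This space, the reference weight of the comparison lemma, and the test polynomials for $n=13,14,15$ require finite numerical computations, which are set out in the Appendix.

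The blow-up analysis follows the scheme of \cite{LZ,Dr,KMS}; compare \cite{AHP,ATWZ}. The counterexamples use the method of \cite{Br,BM}, with a harmonic polynomial of bidegree $(2,2)$ and the symmetry $z\mapsto-z$ as in \cite{ATWZ}. We also need a positive mass theorem at points where $M$ is flat to high order. The theorems of \cite{CCY,CC} concern spherical manifolds, so we prove the statement we need. The proof uses holomorphic volume forms on a K\"ahler filling and a Hodge--Riemann computation borrowed from Berndtsson \cite{Be}. Holomorphic volume forms were used for the K\"ahler mass by Hein and LeBrun \cite{HeL}.

\medskip
\textbf{Organization of the paper:} Section \ref{secP} introduces the charts and computes the second variation. Section \ref{secQ} determines the sign of the quadratic form. Theorem \ref{thmN} is proved in Section \ref{secN} and Theorem \ref{thmC} in Section \ref{secC}. The Appendix contains the numerical computations.

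\section{Preliminaries}\label{secP}

Throughout, $n\ge2$. We identify $\H^n$ with $\{(z,W)\in\C^{n+1}:\Re W=|z|^2\}$ by $W=|z|^2-it$. We write $J_0,\theta_0,L_0$ for the standard objects, $\rho=|W|^{1/2}$, and $B_r=\{\rho<r\}$. The dilations are $\delta_r(z,t)=(rz,r^2t)$, with generator $\Xi$. Fix a smooth cutoff $\chi=\chi(\rho)$, with values in $[0,1]$, equal to $1$ on $B_1$ and supported in $B_2$. Put $\chi_r=\chi\circ\delta_{1/r}$.

Let $S^1$ be the completion of $C_c^\infty(\H^n)$ for $\|u\|^2=\int uL_0u$, and let $S^{-1}$ be its dual. The function $U=c_n|1+W|^{-n}$ solves $L_0U=U^{p_*}$. The left translates of $U_\e=\e^{-n}U\circ\delta_{1/\e}$ are called \emph{bubbles}. If $G_0$ is the fundamental solution of $L_0$ and $\kappa=\int U^{p_*}$, then $\e^{-n}U_\e\to\kappa G_0$ as $\e\to0$.

\begin{theorem}\label{thmL}
{\rm(a)} \cite{MO,Li} The equation $L_0u=u^p$ has no positive solution on $\H^n$ for $1<p<p_*$. For $p=p_*$ every positive solution is a bubble.

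{\rm(b)} \cite{MU} The kernel $\cK\subset S^1$ of $\cL=L_0-p_*U^{p_*-1}$ is the tangent space at $U$ to the family of bubbles.
\end{theorem}

For $\cE\in S^{-1}$, let $\cL^{-1}\cE$ be the unique $\phi\in\cK^\perp$ with $\cL\phi=\cE$ on $\cK^\perp$. The operator $\cL^{-1}-L_0^{-1}$ is compact. We use freely the Hardy, Sobolev and Harnack inequalities, interior subelliptic estimates, and the fact that the Green function of $L$ is positive and asymptotic to $G_0$ near the diagonal (see \cite{FS,JL1}).

\subsection{Graphs}
For a smooth real function $f(z,t)$, let
$$M_f=\{\Re W=|z|^2+f(z,t)\},\qquad t=-\Im W .$$
Fix a large integer $j_0$. With $B(x)$ the ball of center $x$ and radius $(1+\rho(x))/2$, set
$$|f|_\sharp(x)=\sum_{j\le j_0}\sup_{B(x)}(1+\rho)^{j-2}|\nabla_b^jf|,\qquad
\Lambda(f)^2=\int|f|_\sharp^2(1+\rho)^{-4n-2}.$$
Suppose that $\sup|f|_\sharp$ is small. Apply Gray's theorem to the path $M_{sf}$, $0\le s\le1$, using the unique Gray vector field tangent to the contact distribution. This gives a contact diffeomorphism $\H^n\to M_f$. Let $J_f$ be the pulled-back CR structure and $L_f$ the conformal sub-Laplacian of $(J_f,\theta_0)$. Write
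$$\cQ_f(u,v)=\int uL_fv=\int e_f(u,v),\qquad e_f(u,v)=a_f(\nabla_bu,\nabla_bv)+R_fuv .$$
The construction commutes with translations, with $U(n)$, and with the dilations $f\mapsto r^{-2}f\circ\delta_r$, whose generator is
$$Y=\Xi-2 .$$
We have $J_f=J_0$ off the support of $f$. After $B(x)$ is rescaled to unit size, Gray's flow solves an ordinary differential equation with small smooth coefficients depending smoothly on $f$. Hence $J_f(x)$ depends only on $f|_{B(x)}$, and the derivatives of $e_f$ in $f$ satisfy
\begin{equation}\label{De}
|D^ke_f[h_1,\dots,h_k](u,v)|\le C|h_1|_\sharp\cdots|h_k|_\sharp\,[u][v],\qquad k=1,2,3,
\end{equation}
where $[u]=|\nabla_bu|+|u|/(1+\rho)$. By Hardy's inequality, $\|[u]\|_{L^2}\le C\|u\|$. We denote derivatives at $f=0$ by $L'_h$, $\cQ'_h$ and $\cQ''_{g,h}$.

Every polynomial on $\H^n$ is a sum of terms $P(z)W^j\bar W^l$, where $P$ is harmonic of bidegree $(a,b)$. Such a term has weight $a+b+2j+2l$. Let $\cN_k$ be the space of real sums of terms of weight $k$ with
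\begin{equation}\label{normal}
a+j\ge2,\qquad b+l\ge2 .
\end{equation}
Thus $\cN_k=0$ for $k<4$.

By \cite{BdM,HL} and \cite[Theorem 8.1]{Le}, a closed strictly pseudoconvex $M$ with $n\ge2$ bounds a strictly pseudoconvex domain $X$ in a projective manifold. The next lemma is a finite-order version of the normalization of Chern and Moser \cite{CM}.

\begin{lemma}\label{chart}
Near each $x\in M$ there are holomorphic coordinates in which $M=M_f$ over $B_8$, where $f$ is small and
$$f=H_4+\dots+H_{n+2}+O(\rho^{n+3}),\qquad H_k\in\cN_k .$$
In the resulting chart $J=J_f$ and $\theta=c\,\varphi^{2/n}\theta_0$, with $\varphi(0)=1$ and $c$ independent of $x$. The functions $f$ and $\log\varphi$ are bounded in $C^\infty$ uniformly in $x$.
\end{lemma}

\begin{proof}
Strict pseudoconvexity gives coordinates with $f=O(\rho^3)$. Let $h$ and $g$ be holomorphic polynomials of weights $k-1$ and $k$. The substitution $z\mapsto z+h$, $W\mapsto W+g$ changes the part of $f$ of weight $k$ by $\pm\Re(g-2\bar z\cdot h)$ and preserves the lower parts. Since $\bar W=2|z|^2-W$ on $\H^n$, this removes every term violating \eqref{normal}. Do this for $k=3,\dots,n+2$, and then dilate.
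\end{proof}

Multiplying $\theta$ by a constant, we take $c=1$.

\subsection{The second variation}
Define
$$\langle g,h\rangle_*=\langle L'_gU,\cL^{-1}L'_hU\rangle-\tfrac12\cQ''_{g,h}(U,U).$$
By \eqref{De}, $|\langle g,h\rangle_*|\le C\Lambda(g)\Lambda(h)$. Polynomials of weight at most $n+1$ have finite $\Lambda$.

The Cayley transform $\zeta'=2z/(1+W)$, $\zeta=(W-1)/(W+1)$ carries $U^{2/n}\theta_0$ to a round contact form on $S^{2n+1}$. It carries $f$ to the normal displacement $f_S=f/|1+W|^2$, up to a constant. Let $f_{p,q}$ be the component of $f_S$ in $H_{p,q}$. Until the end of Section \ref{secQ}, the letters $p,q$ denote bidegrees.

\begin{prop}\label{second}
Let $f$ be compactly supported, or a polynomial of weight at most $n+1$. Then $\cQ'_f(V,V)=0$ for every bubble $V$, and for some $c>0$
$$\|f\|_*^2=c\sum_{p,q\ge2}K_{p,q}\|f_{p,q}\|_{L^2}^2,\qquad K_{p,q}=\frac{k_pk_q}{D_{p,q}},$$
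where $k_p=p(p-1)(p+n)(p+n+1)$ and $D_{p,q}=2pq+n(p+q-1)$.
\end{prop}

\begin{proof}
Deform the CR structure of the round sphere, keeping the contact form fixed, so that $T^{0,1}$ is spanned by $Z_{\bar\alpha}+sE_{\bar\alpha}{}^\beta Z_\beta+O(s^2)$. The variation formulas (see \cite{ChL,ACMY}) have the form
$$\frac{dR}{ds}=c_1\Re\nabla^{\bar\alpha}\nabla_\beta E_{\bar\alpha}{}^\beta,\qquad
\frac{d^2}{ds^2}\int R=c_2\int\langle i\nabla_TE,E\rangle,$$
with real constants and $c_1\ne0$. The first gives $\cQ'_f(V,V)=0$. Up to real factors, $E=\nabla_{\bar\alpha}\nabla^\beta f_S$ for the path $J_{sf}$, and $E=i\nabla_{\bar\alpha}\nabla^\beta h$ for the contact flow with Hamiltonian $h$.

For $h\in H_{p,q}$, the tensor $\nabla_{\bar\alpha}\nabla_{\bar\beta}h$ is the horizontal part of the ambient antiholomorphic Hessian of $h$. Euler's identity and $\|\db h\|^2=q(p+q+n)\|h\|^2$ show that its squared norm is $A\|h\|^2$, where
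$$A=q(q-1)(p+n)(p+n+1).$$
Let $B$ be $A$ with $p$ and $q$ exchanged. Then $AB=k_pk_q$ and $A-B=(n+1)(q-p)D_{p,q}$. On $H_{p,q}$ the operator $\cL$ acts as a positive constant times $D_{p,q}$, and $T$ as a constant times $i(p-q)$. Since $f_S$ is real, we obtain
$$\|f\|_*^2=\sum_{p+q\ge2}\frac{c_3(A+B)^2-c_4(A-B)^2}{D_{p,q}}\|f_{p,q}\|^2,\qquad c_3>0 .$$
This computation is valid for every smooth $f_S$ on the sphere. If $f_S=\Re h$ with $h\in H_{2,0}$, then $E$ is tangent to the contact flow generated by a multiple of $\Im h$, so the reduced second variation vanishes. Here $AB=0$, and therefore $c_3=c_4$. This proves the formula. For a polynomial, note that $\chi_rf\to f$ for $\Lambda$ and $(\chi_rf)_S\to f_S$ in $L^1$ as $r\to\infty$.
\end{proof}

\begin{lemma}\label{expand}
Let $g,h$ be compactly supported, with $\delta=\sup(|g|_\sharp+|h|_\sharp)$ small, and put $\Lambda=\Lambda(g)+\Lambda(h)$. Let $\phi\in\cK^\perp$ be small, let $u=U+\phi$, and suppose that $L_gu-u_+^{p_*}=\cE$ on $\cK^\perp$. Then $\|\phi\|\le C(\Lambda+\|\cE\|)$ and
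$$-\tfrac12D\cQ_g[h](u,u)=\langle g,h\rangle_*-\langle L'_hU,\cL^{-1}\cE\rangle+O\big((\delta+\|\phi\|^{2/n})(\Lambda+\|\cE\|)^2\big).$$
If $\phi$ is measured from a bubble tending to $U$, and is orthogonal to the kernel at that bubble, the same holds with an additional error $o((\Lambda+\|\cE\|)^2)$.
\end{lemma}

\begin{proof}
By \eqref{De}, $\|L_g-L_0\|\le C\delta$, $\|L'_gU\|\le C\Lambda$ and $\|(L_g-L_0-L'_g)U\|\le C\delta\Lambda$. On $\cK^\perp$ we have $\cL\phi=\cE-(L_g-L_0)u+O(\|\phi\|^{p_*})$. This gives the bound on $\phi$, and
$$\phi=\cL^{-1}(\cE-L'_gU)+O\big((\delta+\|\phi\|^{2/n})(\Lambda+\|\cE\|)\big).$$
Since $\cQ'_h(U,U)=0$, estimate \eqref{De} also gives
$$D\cQ_g[h](u,u)=\cQ''_{g,h}(U,U)+2\langle L'_hU,\phi\rangle+O\big(\delta(\Lambda+\|\phi\|)^2\big).$$
Combine the two formulas. For the last statement, the linear term vanishes at every bubble, and the other terms depend continuously on the bubble.
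\end{proof}

\section{The Pohozaev quadratic form}\label{secQ}

Put $\cP(f)=\langle f,Yf\rangle_*$.

\begin{theorem}\label{thmQ}
{\rm(a)} If $n\le12$, then $\cP$ is positive definite on $\cN_4\oplus\dots\oplus\cN_{n+1}$.

{\rm(b)} Let $n\ge13$, and let $P\ne0$ be a real harmonic polynomial of bidegree $(2,2)$. There is a real polynomial $H=P(z)g(|z|^2,t)$, even in $t$ and of weight at most $12$, with $\cP(H)<0$.
\end{theorem}

We extend the forms to complex functions as Hermitian forms. Expand $f$ in an orthogonal basis of bihomogeneous harmonic polynomials in $z$. Different terms do not interact, so it is enough to consider $f=P(z)g(W,\bar W)$, with $P$ of bidegree $(a,b)$. Put
$$N=n+a+b,\qquad a'=(2-a)_+,\qquad b'=(2-b)_+ .$$
We write $(s)_j$ for the rising factorial.

Let $R_{i,k}$ be the disc polynomials, orthogonal for the probability measure proportional to $(1-|\zeta|^2)^{N-1}$ and normalized by $R_{i,k}(1)=1$. We use the following classical facts \cite{Ko}. The function $P(\zeta')R_{p-a,q-b}(\zeta)$ lies in $H_{p,q}$, and
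\begin{gather}
\|R_{i,k}\|^{-2}=\frac{i+k+N}{N}\frac{(N)_i(N)_k}{i!\,k!},\qquad
\langle\zeta^{i+r}\bar\zeta^{k+r},R_{i,k}\rangle=\frac{N!\,(i+r)!\,(k+r)!}{r!\,(N+i+k+r)!},\label{disc1}\\
(i+k+N)\zeta R_{i,k}=(i+N)R_{i+1,k}+kR_{i,k-1}.\label{disc2}
\end{gather}
If $f_S=P(\zeta')\psi(\zeta)$, set $\hat f(p,q)=\langle\psi,R_{p-a,q-b}\rangle$. Only the quadrant $p\ge\max(a,2)$, $q\ge\max(b,2)$ contributes to $\|f\|_*$.

\begin{lemma}\label{fourier}
Let $f$ be a sum of terms satisfying \eqref{normal}, of weight at most $k=a+b+2(a'+b'+d)\le n+2$. On the quadrant,
$$\hat f=\hat f_0\,\Phi,\qquad \hat f_0(p,q)=\frac{\Gamma(p+a'-1)\Gamma(q+b'-1)}{\Gamma(p+n+2-b')\Gamma(q+n+2-a')}.$$
The map $f\mapsto\Phi$ is a bijection onto the polynomials of total degree at most $d$ in $D_{p,q}$ and $p-q$. In particular, $\Phi$ has degree at most $d$ in each of $p$ and $q$.
\end{lemma}

\begin{proof}
For $f=P(z)(1+W)^j(1+\bar W)^l$, the function $\psi$ is a multiple of $(1-\zeta)^{-s}(1-\bar\zeta)^{-s'}$, where $s=a+j-1$ and $s'=b+l-1$. By \eqref{disc1} and Gauss's summation formula, $\hat f(p,q)$ is a nonzero multiple of
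$$\frac{(s)_{p-a}(s')_{q-b}}{\Gamma(p+n+2-l)\Gamma(q+n+2-j)} .$$
This vanishes on the quadrant if \eqref{normal} fails. Otherwise it is a multiple of $\hat f_0\Phi_{jl}$, where
$$\Phi_{jl}=\prod_{i=a'}^{j-1}(p+i-1)(q+n+1-i)\prod_{i=b'}^{l-1}(q+i-1)(p+n+1-i).$$
Each factor in these products is affine in $D_{p,q}$ and $p-q$. For $j'\ge a'$ and $l'\ge b'$, the number $\Phi_{jl}(1-j',1-l')$ vanishes unless $j'\ge j$ and $l'\ge l$, and it is nonzero when $(j',l')=(j,l)$. So the $\Phi_{jl}$ are independent, and a count of dimensions finishes the proof.
\end{proof}

\begin{lemma}\label{edges}
If $k\le n+1$, then up to a positive constant
\begin{equation}\label{edgesum}
\cP(f)=\Re\sum\Big(c(p,q)\Phi(p,q)\overline{\Phi(p+1,q)}+\tilde c(p,q)\Phi(p,q)\overline{\Phi(p,q+1)}\Big).
\end{equation}
The sum runs over the quadrant and converges absolutely. Here
\begin{equation}\label{weight}
\begin{split}
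c(p,q)={}&\frac{(N)_{p-a+1}(N)_{q-b}}{(p-a)!\,(q-b)!}\,\hat f_0(p,q)\hat f_0(p+1,q)\\
&\times(p-1)p(p+n+1)(p+n+2)\frac{k_q}{D_{p,q}}\Big(1-\frac{q-1}{D_{p+1,q}}\Big),
\end{split}
\end{equation}
and $\tilde c$ is obtained by exchanging $(p,a)$ with $(q,b)$.
\end{lemma}

\begin{proof}
On the sphere, $Y$ acts on $f_S$ as $\de_\zeta-\zeta(\mathsf E-1)$ plus its conjugate, where $\mathsf E$ is the holomorphic Euler operator. For $h\in H_{p,q}$ we have $\de_{\bar\zeta}h=(p+q+n)(\zeta h)_{p,q-1}$. Hence
$$Yh=-(p-1)(\zeta h)_{p+1,q}+(q+n+1)(\zeta h)_{p,q-1}+\text{sym},$$
where ``sym'' denotes the terms with $(p,a,\zeta)$ and $(q,b,\bar\zeta)$ exchanged. By \eqref{disc2},
\begin{equation}\label{Yhat}
\begin{split}
(p+q+n)\widehat{Yf}(p,q)={}&(p+n+2)(p+n+b)\hat f(p+1,q)\\
&-(p-2)(p-a)\hat f(p-1,q)+\text{sym}.
\end{split}
\end{equation}
Insert this in Proposition \ref{second}. The two contributions of an edge combine by the identity
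$$(p+n+2)K_{p,q}-(p-1)K_{p+1,q}=n(p-1)p(p+n+1)(p+n+2)\frac{k_q}{D_{p,q}}\Big(1-\frac{q-1}{D_{p+1,q}}\Big).$$
The terms of the series for $\|f\|_*^2$, and those of \eqref{edgesum}, are $O((p+q)(pq)^{k-n-4})$. When the sum is truncated to $p,q\le r$, the unmatched boundary terms total $O(1/r)$. This justifies the rearrangement.
\end{proof}

Thus $\cP$ is a sum of one-dimensional forms, one for each horizontal or vertical line. We compare all of them with the sequence $c_*$ defined by $c_*(0)=1$ and
$$\frac{c_*(x+1)}{c_*(x)}=r_*(x)=\frac{x^2+4.17x+4.48}{(x+1)(x+13.5)},\qquad x=0,1,2,\dots$$
These decimals are exact.

\begin{lemma}\label{compare}
Let $c(x)>0$ satisfy $c(x+1)/c(x)\ge r_*(x)$ for all $x\ge0$. Let $\phi\ne0$ be a real polynomial of degree at most $4$. Then $\sum_{x\ge0}c(x)\phi(x)\phi(x+1)>0$ whenever the series converges absolutely.
\end{lemma}

\begin{proof}
Let $T_k(\phi)=\sum_{x\ge k}c_*(x)\phi(x)\phi(x+1)$. By Lemma \ref{A1}, $T_0$ is positive definite. We claim that $T_k\ge0$ for every $k$. Since $c_*(x)\sim Cx^{-10.33}$, suitable rescalings of the forms $T_k$ converge to $\int_1^\infty s^{-10.33}\phi(s)^2ds$. So the claim holds for large $k$.

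Suppose that it holds for all $j>k$. The sequence $r_*(x)$ is increasing, so $\gamma(x)=c_*(x-k)/c_*(x)$ is nonincreasing for $x\ge k$. Summation by parts gives
$$\gamma(k)T_k(\phi)=T_0(\phi(\cdot+k))+\sum_{j>k}\big(\gamma(j-1)-\gamma(j)\big)T_j(\phi)\ge0 ,$$
which proves the claim. Finally, $c/c_*$ is nondecreasing. A second summation by parts bounds the given series below by $c(0)T_0(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmQ}]
(a) We may assume that $\Phi$ is real. Since $4+2d\le n+1\le13$, we have $d\le4$. Fix $q$, and put $x=p-\max(a,2)$ and $s=n(q-1)/(2q+n)$. Then $D_{p,q}=(2q+n)(p+s)$, and the last factor of \eqref{weight} increases with $p$. Hence
$$r(x):=\frac{c(p+1,q)}{c(p,q)}\ge\frac{\alpha_a\beta_b}{x+1}\cdot\frac{p+s}{p+s+1},$$
where
\begin{align*}
&\alpha_0=(p+1)(p+2),&&\alpha_1=(p+1)^2,&&\alpha_a=p(p+1)\quad(a\ge2),\\
&\beta_0=\tfrac{p+n+3}{(p+n)(p+n+1)},&&\beta_1=\tfrac{p+n+3}{(p+n+1)^2},&&\beta_b=\tfrac{p+n+b+1}{(p+n+1)(p+n+2)}\quad(b\ge2).
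\end{align*}
Each $\beta_b$ is at least $\beta_2$, which decreases with $n$. The number $s$ increases with $n$ and $q$, and $q\geq\max(b,2)$. We obtain the following lower bounds for $\frac{(x+1)r(x)}{(x+2)(x+3)}$:
$$\renewcommand{\arraystretch}{1.7}
\begin{array}{l|l}
a\ne2&\frac{x+17}{(x+15)(x+16)}\\
a=2,\ n\le10&\frac{(x+15)(x+7/3)}{(x+13)(x+14)(x+10/3)}\\
a=2,\ n=11&\frac{(x+16)(x+41/15)}{(x+14)(x+15)(x+56/15)}\\
a=2,\ n=12,\ b\le1&\frac{(x+17)(x+11/4)}{(x+15)^2(x+15/4)}\\
a=2,\ n=12,\ b\ge3&\frac{(x+18)(x+10/3)}{(x+15)(x+16)(x+13/3)}
\end{array}$$
For $x\ge0$, the first three bounds are at least the fourth. For the last two, after clearing denominators, the inequality $r\ge r_*$ follows from the positivity on $[0,\infty)$ of
\begin{gather*}
0.33x^4+2.9075x^3-4.825x^2+5.4375x+6.75,\\
0.99x^4+6.04x^3-0.79x^2+372.56x+602.4 .
\end{gather*}
In both, the cubic and linear terms dominate the negative term. Vertical lines are symmetric. So Lemma \ref{compare} applies to every line, unless $n=12$ and $(a,b)=(2,2)$. That case is Lemma \ref{A2}.

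(b) For $a=b=2$, the reflection $t\mapsto-t$ exchanges $p$ and $q$. Real symmetric polynomials $\Phi$ correspond to real $g$ which are even in $t$. Lemma \ref{A3} provides such a $\Phi$ with $d\le4$ for which \eqref{edgesum} is negative.
\end{proof}

The weight $n+2$ contributes a logarithm.

\begin{lemma}\label{log}
Let $n\le12$ and $H_k\in\cN_k$. Put $g=\chi_{\sigma\ell}\sum_{k=4}^{n+2}\ell^{2-k}H_k$ and
\begin{equation}\label{eta}
\eta^2=\sum_{k=4}^{n+1}|H_k|^2\ell^{4-2k}+|H_{n+2}|^2\ell^{-2n}\log\ell .
\end{equation}
There are $c,C>0$ such that, for $0<\sigma\le1$ and $\ell\ge\ell(\sigma)$,
$$\cP(g)\ge c\eta^2,\qquad\Lambda(g)+\Lambda(Yg)\le C\eta .$$
\end{lemma}

\begin{proof}
The bound on $\Lambda$ is direct. Let $H\in\cN_{n+2}$ with $|H|=1$. We claim that $\|\chi_rH\|_*^2\ge c\log r$ for large $r$.

By Lemma \ref{fourier}, a nonzero component of $H$ gives a polynomial $\Phi$ of exact degree $d$. On at least one of any $d+1$ horizontal lines, $\Phi$ has degree $d$ in $p$. On that line, $K_{p,q}$ times the squared norm of the $(p,q)$ component is asymptotic to a positive multiple of $1/p$. Hence, for $\nu>0$, the modes $p,q\le r^\nu$ of $H$ contribute at least $c\nu\log r$, uniformly in $H$. On the other hand, $((1-\chi_r)H)_S$ has $L^1$ norm $O(r^{-n-4})$. Its contribution to these modes tends to zero if $\nu$ is small. The claim follows.

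Now $Y(\chi_rH)=n\chi_rH+(\Xi\chi_r)H$, and the last term has bounded $\Lambda$. So $\cP(\chi_rH)\ge c\log r$. The functions $\chi_rH/\sqrt{\log r}$ are bounded for $\|\cdot\|_*$ and their coefficients tend to zero, so they tend to zero weakly. For $k\le n+1$, both $\chi_rH_k$ and $Y(\chi_rH_k)$ converge strongly. Thus the cross terms with the weight $n+2$ are $o(\eta^2)$, and Theorem \ref{thmQ}(a) finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thmN}}\label{secN}

Let $n\ge13$ and fix $P$ as in Theorem \ref{thmQ}(b). Let $\mathcal V$ be the space of real polynomials $P(z)g(|z|^2,t)$, even in $t$ and of weight at most $12$. Write
$$f_{s,\tau}(z,t)=e^{-2s}f(e^sz,e^{2s}t+\tau),\qquad F_H(s,\tau)=\|H_{s,\tau}\|_*^2 .$$

\begin{lemma}\label{rectangle}
There are $H\in\mathcal V$ and a closed rectangle $\mathcal R$ such that $\nabla F_H$ does not vanish on $\de\mathcal R$ and has nonzero degree in $\mathcal R$.
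\end{lemma}

\begin{proof}
For $H\in\mathcal V$, the function $F_H$ is even in $\tau$, and $\de_sF_H(0,0)=2\cP(H)$. We have $\cP(P)=2\|P\|_*^2>0$, so $\cP$ is indefinite on $\mathcal V$.

The quadratic form $\mathcal T(H)=\de_\tau^2F_H(0,0)$ vanishes at $P$. It is not zero, because $\mathcal T(P\cdot(t^2+c))$ is affine in $c$ with slope $4\|P\|_*^2$. Hence $\mathcal T$ is not a multiple of $\cP$. A quadratic form which vanishes on the null cone of an indefinite form is a multiple of that form. So there is $H$ with $\cP(H)=0$ and $\mathcal T(H)\ne0$.

The function $\de_sF_H(\cdot,0)$ is a nonzero exponential polynomial. Choose $s_1>0$ so small that $\de_sF_H(s_1,0)\ne0$ and $\de_\tau^2F_H(\cdot,0)\ne0$ on $[0,s_1]$. Since $\cP$ is indefinite, a small perturbation of $H$ makes $\de_sF_H(0,0)$ and $\de_sF_H(s_1,0)$ have opposite signs. Take $\mathcal R=[0,s_1]\times[-\tau_1,\tau_1]$ with $\tau_1$ small. Then each component of $\nabla F_H$ has opposite signs on the corresponding pair of sides.
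\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN}]
Put $t_k=4^{-k}$, $r_k=2^{-k}/10$, $\e_k=2^{-k^2}$ and
$$f(z,t)=\sum_{k\ge k_0}\e_k^{13}\,\chi_{r_k}(z,t-t_k)\,H\Big(\frac z{\e_k},\frac{t-t_k}{\e_k^2}\Big).$$
The supports are disjoint, and the $k$-th term is $O(\e_kr_k^{-2j})$ in $C^j$. So $f$ is smooth, compactly supported and even in $z$, and it tends to zero in $C^\infty$ as $k_0\to\infty$. Let $M$ be the closure of the Cayley image of $M_f$. For large $k_0$ it is strictly convex and has positive CR Yamabe constant.

Let $f^k(z,t)=\e_k^{-2}f(\e_kz,t_k+\e_k^2t)$. Then
$$f^k=\e_k^{11}\chi_{r_k/\e_k}H+h^k,$$
where $h^k$ vanishes for $\rho\le r_k/\e_k$. Moreover $\sup|f^k|_\sharp\le\delta$, with $\delta\to0$ as $k_0\to\infty$. Hence
$$\Lambda(h^k)\le C(\e_k/r_k)^n=o(\e_k^{11}).$$
The same bounds hold for $g=f^k_{s,\tau}$ and its first derivatives in $(s,\tau)\in\mathcal R$.

Let $I_g(u)=\cQ_g(u,u)-\frac2{p_*+1}\int u_+^{p_*+1}$. By the implicit function theorem there is a unique small $\phi_g\in\cK^\perp$ such that $I_g'(U+\phi_g)$ vanishes on $\cK^\perp$. It is even in $z$ and is $C^1$ in $(s,\tau)$. Put $\mathcal F_k(s,\tau)=I_g(U+\phi_g)$. With $u=U+\phi_g$, the derivatives of $\mathcal F_k$ are $D\cQ_g[\de_sg](u,u)$ and $D\cQ_g[\de_\tau g](u,u)$. Lemma \ref{expand}, with $\cE=0$, gives
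$$-\e_k^{-22}\nabla\mathcal F_k=\nabla F_H+O(\delta)+o(1)\qquad\text{on }\mathcal R .$$
Fix $k_0$ large. By Lemma \ref{rectangle}, $\mathcal F_k$ has a critical point for every large $k$.

The even part of $\cK$ is spanned by the infinitesimal dilation and $t$-translation of $U$. By the Lyapunov--Schmidt method \cite{AM} and symmetric criticality, we get a critical point of $I_g$. Undoing the scaling gives an even critical point $u_k$ of $I_f$. Testing with the negative part shows that $u_k\ge0$. By regularity theory \cite{JL1}, $u_k$ defines a smooth positive solution on $M$. These solutions concentrate in $L^{p_*+1}$ at the scale $\e_k$, so their maxima diverge.

Finally, integrating Lemma \ref{expand} along the segment from $0$ to $g$ gives
$$I_f(u_k)=I_0(U)-\e_k^{22}\big(F_H+O(\delta)+o(1)\big)<I_0(U).$$
On the standard sphere every solution has energy $I_0(U)$ \cite{JL2}. So $M$ is not the standard sphere.
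\end{proof}

\section{Compactness}\label{secC}

\subsection{The Pohozaev estimate}
Put $Z=\Xi+n$ and $\dot e_f=De_f[Yf]$. Equivariance under dilations gives $(\Xi+2n+2)e_f(u,u)=2e_f(u,Zu)+\dot e_f(u,u)$. Hence
\begin{equation}\label{Poh}
\int\chi_r\,Zu\,L_fu=\mathcal B_f^r(u)-\frac12\int\chi_r\,\dot e_f(u,u),
\end{equation}
where
$$\mathcal B_f^r(u)=\int\Big(Zu\;a_f(\nabla_bu,\nabla_b\chi_r)-\tfrac12(\Xi\chi_r)e_f(u,u)\Big).$$
If $L_0h=0$, we apply \eqref{Poh} to $\kappa^{-1}\e^{-n}U_\e+h$ and let $\e\to0$. This gives
\begin{equation}\label{flux}
\mathcal B_0^r(G_0+h)=nh(0).
\end{equation}
For small $\sigma>0$, set
$$f_\sigma=(1-\chi_\sigma)f,\qquad \m_\sigma(u)=\mathcal B^1_f(u)-\frac12\int\chi\,\dot e_{f_\sigma}(u,u).$$

\begin{prop}\label{local}
Let $n\le12$. Let $f_i,\varphi_i$ be as in Lemma \ref{chart}, with $f_i\to f$ in $C^\infty$. Let $\ell_i\to\infty$ and $0\le\tau_i=p_*-p_i\to0$, and put $F_i=\ell_i^2f_i\circ\delta_{1/\ell_i}$. Suppose that
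$$L_{F_i}v_i=(\varphi_i\circ\delta_{1/\ell_i})^{\tau_i}v_i^{p_i},\qquad0<v_i\le CU\quad\text{in }B_{4\ell_i},$$
and that $v_i\to U$ locally. Then, along a subsequence, $\kappa^{-1}\ell_i^{2n}v_i\circ\delta_{\ell_i}$ converges in $C^\infty_{\rm loc}(B_4\setminus\{0\})$ to a fundamental solution $\Gamma$ of $L_f$ with pole at $0$. Moreover
$$f=O(\rho^{n+3})\qquad\text{and}\qquad\limsup_{\sigma\to0}\m_\sigma(\Gamma)\le0 .$$
\end{prop}

\begin{proof}
The convergence follows from interior estimates and dominated convergence. Interior estimates also give $[v_i]\le C(1+\rho)^{-2n-1}$ in $B_{3\ell_i}$. We drop the index $i$. Below, $o(1)$ refers to $i\to\infty$ with $\sigma$ fixed, and $c,C$ do not depend on $\sigma$.

Let $g=\chi_{\sigma\ell}F$, and define $\eta\to0$ by \eqref{eta}, using the Taylor coefficients $H_k$ of $f_i$. Write $g=g_1+g_2$, where $g_1$ is the function of Lemma \ref{log}. Then
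\begin{equation}\label{rem}
\sup(|g|_\sharp+|Yg|_\sharp)\le C\sigma^2,\qquad\Lambda(g_2)+\Lambda(Yg_2)\le C\sigma\ell^{-n}.
\end{equation}

Apply \eqref{Poh} to $v$ with $r=\ell$. Since $n-\frac{2n+2}{p+1}=-\frac{n\tau}{p+1}$, integration by parts shows that the left side is $-(c_0+o(1))\tau+o(\ell^{-2n})$, with $c_0>0$. Therefore
\begin{equation}\label{balance}
\kappa^2\ell^{-2n}\big(\m_\sigma(\Gamma)+\varrho_\sigma+o(1)\big)-\tfrac12D\cQ_g[Yg](v,v)+(c_0+o(1))\tau=0,
\end{equation}
where $\varrho_\sigma=-\frac12\int(\dot e_f-\dot e_{\chi_\sigma f}-\dot e_{f_\sigma})(\Gamma,\Gamma)$. The integrand of $\varrho_\sigma$ is supported where $\rho$ is comparable to $\sigma$, and its part linear in $f$ vanishes.

The function $w=\chi_\ell v$ tends to $U$ in $S^1$. So it is the sum of a bubble tending to $U$ and a small function orthogonal to the kernel at that bubble. It satisfies $L_gw-w^{p_*}=\cE_1+\cE_2$, where
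$$\cE_1=(L_g-L_F)w+[L_F,\chi_\ell]v,\qquad\|\cE_2\|\le C\tau+o(\ell^{-n}).$$
Transport $\ell^n\cE_1$ back to the scale of $f$ by the isometric action of dilations on $S^{-1}$. It is then supported in a fixed annulus and converges smoothly. Thus $E_\sigma=\lim\ell^n\|\cE_1\|$ exists, and at the scale of $v$ we have $\ell^n\cE_1\rightharpoonup0$. It follows that $\cL^{-1}\cE_1=L_0^{-1}\cE_1+o(\ell^{-n})$. Lemmas \ref{expand} and \ref{log}, together with \eqref{rem}, give
\begin{equation}\label{lower}
\begin{split}
-\tfrac12D\cQ_g[Yg](v,v)\ge{}&c\eta^2-\langle L'_{Yg}U,L_0^{-1}\cE_1\rangle\\
&-(C\sigma^2+o(1))\big(\eta^2+(1+E_\sigma^2)\ell^{-2n}\big)-o(\tau).
\end{split}
\end{equation}

First fix one small $\sigma$. The pairing in \eqref{lower} is $O(\eta\ell^{-n}+\ell^{-2n})$, so \eqref{balance} yields $\eta^2+\tau\le C\ell^{-2n}$. By \eqref{eta}, all the $H_k$ tend to zero. Hence $f=O(\rho^{n+3})$.

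Now let $\sigma$ vary. Since $f=O(\rho^{n+3})$ and $\int_{B_r}\rho^{2n+2}\rho^{-4n-2}\le Cr^2$, estimate \eqref{De} gives $E_\sigma\le C$ and $|\varrho_\sigma|\le C\sigma^2$. By \eqref{rem}, the part of the pairing which comes from $g_2$ is at most $C\sigma\ell^{-2n}$.

For the other part we work at the scale of $f$. There $\ell^nL'_{Yg_1}U$ is bounded in $S^{-1}$, because $\eta\le C\ell^{-n}$. It tends to zero locally uniformly away from the origin, because $H_k\to0$. So it tends to zero weakly, while $\ell^nL_0^{-1}\cE_1$ converges strongly. This part is therefore $o(\ell^{-2n})$. Now \eqref{balance} and \eqref{lower} give $\m_\sigma(\Gamma)\le C\sigma$.
\end{proof}

\subsection{Positivity of the mass}
In this subsection $n\ge2$ is arbitrary and the CR Yamabe constant of $M$ is positive. Suppose that $f=O(\rho^{n+3})$ in a chart at $x\in M$. Choose a contact form $\theta$ equal to $\theta_0$ on $B_4$, and let $G$ be the Green function with pole $x$.

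Replacing $f$ by $f_\sigma$ gives a domain $X_\sigma$, whose boundary is $M$ with a CR structure $J_\sigma$ equal to $J_0$ on $B_\sigma$. The coefficients of the corresponding operator $L_\sigma$ converge uniformly to those of $L$. In particular $L_\sigma$ is uniformly coercive. Let $G_\sigma$ be its Green function with pole $x$, and put
$$A_\sigma=(G_\sigma-G_0)(0).$$

\begin{lemma}\label{mass}
If $\Gamma=G+h$ with $L_fh=0$ in $B_4$, then $\m_\sigma(\Gamma)=n(A_\sigma+h(0))+o(1)$ as $\sigma\to0$. Also $G_\sigma\to G$ in $C^\infty_{\rm loc}(M\setminus\{x\})$.
\end{lemma}

\begin{proof}
Let $\psi=L_\sigma^{-1}(L-L_\sigma)\Gamma$. By \eqref{De}, its energy norm is $O(\sigma)$. So $\psi\to0$ smoothly away from $x$, and \eqref{De} gives $\m_\sigma(\Gamma+\psi)=\m_\sigma(\Gamma)+O(\sigma)$. Taking $h=0$ proves the second statement.

We have $\Gamma+\psi=G_\sigma+h+\psi'$, where $\psi'=L_\sigma^{-1}(L-L_\sigma)h$ tends to zero uniformly. Use \eqref{Poh} for $f_\sigma$, with the cutoff $\chi-\chi_r$ and $r\ll\sigma$. Together with \eqref{flux}, it gives
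$$\m_\sigma(\Gamma+\psi)=\mathcal B_0^r(\Gamma+\psi)=n\big(A_\sigma+h(0)+\psi'(0)\big).\qedhere$$
\end{proof}

Let $X$ be any relatively compact strictly pseudoconvex domain in a K\"ahler manifold of complex dimension $m=n+1$, with K\"ahler form $\omega$. Let $\vartheta$ be a positive contact form on $M=\de X$, with Reeb field $T$. For a holomorphic $m$-form $\Omega$ put $\alpha=-i\,\iota_T\Omega$, and extend $\alpha$ to an $(n,0)$-form on $\overline X$. Set
$$\|\Omega\|_X^2=i^{m^2}\!\int_X\Omega\wedge\overline\Omega,\qquad
\|\Omega\|_\vartheta^2=i^{m^2}\!\int_M\alpha\wedge\overline\Omega=\int_M|\Omega|^2dV_\vartheta,\qquad
\lambda=\inf_\Omega\frac{\|\Omega\|_\vartheta^2}{\|\Omega\|_X^2}.$$
For an $(n,0)$-form $\gamma$, let $q(\gamma)=i^{m^2}\int_M\gamma\wedge d\bar\gamma$. If $\gamma|_M=\vartheta\wedge\gamma'$, then $q(\gamma)=i^{m^2}\int_M\vartheta\wedge d\vartheta\wedge\gamma'\wedge\bar\gamma'$. This is a positive multiple of the squared $L^2$ norm of $\gamma|_M$.

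\begin{lemma}\label{hodge}
The infimum $\lambda$ is attained by a form $\Omega$ which is smooth on $\overline X$. There are a smooth $(n,0)$-form $\gamma$ with $\gamma|_M=\vartheta\wedge\gamma'$ and a closed $(n,1)$-form $\beta$ such that $d(\alpha+\gamma)=\lambda\Omega+\beta$ and
\begin{equation}\label{Bochner}
n\lambda\|\Omega\|_\vartheta^2=\int_M\big(|\nabla_b\Omega|^2+R_\vartheta|\Omega|^2\big)dV_\vartheta+n\|\beta\|_{L^2(X)}^2+nq(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
The Hardy space embeds compactly in the Bergman space, so a minimizer exists. It satisfies $\Omega=\lambda\Pi\mathsf B\Omega$, where $\Pi$ is the Szeg\H o projection and $\mathsf B$ is the Poisson operator followed by its adjoint. Since $\mathsf B$ has order $-1$ and $\Pi$ preserves Sobolev spaces \cite{BS}, the minimizer is smooth.

By Stokes' theorem, $\langle\de\alpha,\Omega'\rangle_X=\langle\Omega,\Omega'\rangle_\vartheta=\lambda\langle\Omega,\Omega'\rangle_X$ for holomorphic $\Omega'$ smooth on $\overline X$. So the Bergman projection of $\de\alpha$ is $\lambda\Omega$.

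There are no harmonic $(m,j)$-forms with $j\ge1$ on $X$ \cite{GR}, and the $\db$-Neumann operator $\mathsf N$ preserves smoothness \cite{FK}. Multiplication by $\omega$ identifies $(n,0)$-forms with $(m,1)$-forms. Under this identification the formal adjoint $\mathfrak d$ of $\db$ becomes a multiple of $\de$. The boundary condition for $\db^*$ becomes divisibility of $\gamma|_M$ by $\vartheta$. Put $\mathsf a=\alpha\wedge\omega$, and define $\gamma$ by
$$\gamma\wedge\omega=-\mathsf N\db\mathfrak d\mathsf a-\db^*\mathsf N\db\mathsf a .$$
Then $\gamma$ satisfies the boundary condition. Moreover $\de(\alpha+\gamma)=\lambda\Omega$, and $\beta=\db(\alpha+\gamma)$ satisfies $\beta\wedge\omega=0$. Stokes' theorem and the Hodge--Riemann relation give
$$q(\alpha+\gamma)=\lambda^2\|\Omega\|_X^2-\|\beta\|^2=\lambda\|\Omega\|_\vartheta^2-\|\beta\|^2 .$$

On $M$ we have $d\alpha=-i\,\mathrm{Lie}_T\Omega$, which is divisible by $\vartheta$. Hence $q(\alpha+\gamma)=q(\alpha)+q(\gamma)$. The torsion part of $\mathrm{Lie}_T\Omega$ does not contribute to $q(\alpha)$, by type. Thus $q(\alpha)=\langle\Omega,-i\nabla_T\Omega\rangle_\vartheta$. Finally $\nabla^{0,1}\Omega=0$, so the commutation formula on the canonical bundle gives
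$$n\langle\Omega,-i\nabla_T\Omega\rangle_\vartheta=\int_M\big(|\nabla_b\Omega|^2+R_\vartheta|\Omega|^2\big)dV_\vartheta.\qedhere$$
\end{proof}

\begin{prop}\label{PMT}
If $M$ is not CR equivalent to the standard sphere, then $\liminf_{\sigma\to0}A_\sigma>0$.
\end{prop}

\begin{proof}
\emph{Step 1: a nearly round contact form.} Fix $\sigma$ and $r\ll\sigma$. On $\de X_\sigma$ put
$$V=L_\sigma^{-1}(\chi_rU_\e^{p_*}),\qquad\vartheta=V^{2/n}\theta .$$
By Green's formula, $\kappa^{-1}\e^{-n}V\to G_\sigma$ smoothly away from $x$ as $\e\to0$. On $B_{2r}$,
$$V=U_\e+\kappa\e^n(G_\sigma-G_0)+O(\e^{n+1}).$$
So $s=V/U_\e-1$ is $O((\e+\rho)^{2n})$ there, and we may assume that $|s|\le\frac12$. With $d\mu=U_\e^{p_*+1}dV_{\theta_0}$, we have
$$\int_{B_{2r}}s\,d\mu=(\kappa^2A_\sigma+o(1))\e^{2n},\qquad\int_{B_{2r}}s^2d\mu=O(\e^{2n+2}).$$
The complement of $B_r$ has $\vartheta$-volume $O(\e^{2n+2})$, and $R_\vartheta=\chi_r(1+s)^{-p_*}\le4$. Let $\mathsf v$ be the volume of $\vartheta$ and $\bar R$ the mean of $R_\vartheta$. Then
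\begin{equation}\label{meanR}
\bar R\,\mathsf v=\mathsf v-(p_*\kappa^2A_\sigma+o(1))\e^{2n},\qquad\|R_\vartheta-\bar R\|_{L^2}=O(\e^{n+1}).
\end{equation}

For $\e\le\e(\sigma)$, and with $\bar w$ the mean of $w$, we also have
\begin{equation}\label{SP}
\|w-\bar w\|_{L^{p_*+1}(\vartheta)}\le C\|\nabla_bw\|_{L^2(\vartheta)},
\end{equation}
where $C$ does not depend on $\sigma$. Indeed, the CR Yamabe constants are bounded below and $R_\vartheta\le4$, so there is a uniform Sobolev inequality. It prevents $L^2$ mass from concentrating on sets of small volume. Outside such sets $\vartheta$ converges to the round form as $\e\to0$. Hence the first positive eigenvalue of $-\Delta_b$ is asymptotically at least that of the sphere, and \eqref{SP} follows.

\emph{Step 2: an upper bound for $\lambda$.} Let $\Omega_0=\e^{n+2}(W+\e^2)^{-n-2}dz\wedge dW$ on $\{\Re W>|z|^2\}$. It corresponds to a constant form on the ball. For the contact form $U_\e^{2/n}\theta_0$ it has constant length, and its quotient is $1/n$.

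Cut off $\Omega_0$ near $x$ and take the Bergman projection on $X_\sigma$. The correction is $O(\e^{n+2})$ in every $C^k(\overline X_\sigma)$. Altogether $\|\cdot\|_X^2$ changes by $O(\e^{2n+4})$, and the cutoff and the correction contribute $O(\e^{2n+2})$ to $\|\cdot\|_\vartheta^2$. Passing from $U_\e^{2/n}\theta_0$ to $\vartheta$ multiplies $|\Omega|^2dV$ by $(1+s)^{-2/n}$. Therefore
\begin{equation}\label{lambda}
n\lambda\mathsf v\le\mathsf v-\big(\tfrac2n\kappa^2A_\sigma+o(1)\big)\e^{2n}.
\end{equation}

\emph{Step 3: the deficit.} Take $\Omega$ from Lemma \ref{hodge}, with $\|\Omega\|_\vartheta^2=\mathsf v$, and let $w=|\Omega|$. Then
$$\int R_\vartheta w^2=\bar R\,\mathsf v+\int(R_\vartheta-\bar R)\big(2\bar w(w-\bar w)+(w-\bar w)^2\big).$$
By \eqref{meanR}, \eqref{SP} and Kato's inequality, the last integral is at least $-\frac12\int|\nabla_b\Omega|^2-o(\e^{2n})$. Since $p_*-\frac2n=1$, formulas \eqref{Bochner}, \eqref{meanR} and \eqref{lambda} give
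\begin{equation}\label{deficit}
\frac12\int|\nabla_b\Omega|^2dV_\vartheta+n\|\beta\|^2+nq(\gamma)\le(\kappa^2A_\sigma+o(1))\e^{2n}.
\end{equation}
In particular $A_\sigma\ge0$.

\emph{Step 4: rigidity.} Suppose that $A_\sigma\to0$ along a sequence $\sigma\to0$. Put $\mathsf t=(\kappa\e^n)^{2/n}$ and $\hat\vartheta=G^{2/n}\theta$. Choose $\e=\e(\sigma)$ so small that the left side of \eqref{deficit} is $o(\mathsf t^n)$ and $\mathsf t^{-1}\vartheta\to\hat\vartheta$ smoothly on compact subsets of $M\setminus\{x\}$.

Rescale \eqref{SP} and \eqref{deficit} by $\mathsf t$. They show that a subsequence of $\mathsf t^{-(n+2)/2}\Omega|_M$ converges in $L^2_{\rm loc}(M\setminus\{x\})$ to a section $\hat\Omega$ of the canonical bundle. With respect to $\hat\vartheta$, it satisfies $|\hat\Omega|=1$ and $\nabla_b\hat\Omega=0$, so it is smooth. Moreover $\mathsf t^{-n/2}\alpha|_M\to-i\,\iota_{\hat T}\hat\Omega$, where $\hat T$ is the Reeb field of $\hat\vartheta$.

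Divide the equation $d(\alpha+\gamma)=\lambda\Omega+\beta$ by $\mathsf t^{n/2}$ and restrict it to $M\setminus\{x\}$. The terms with $\gamma$ and $\Omega$ tend to zero as distributions. So does the term with $\beta$, because $\int_M\beta\wedge\psi=\pm\int_{X_\sigma}\beta\wedge d\psi$ for test forms $\psi$. Hence $\mathrm{Lie}_{\hat T}\hat\Omega=0$. The canonical bundle determines the CR structure, so $\hat T$ is an infinitesimal CR automorphism of $M\setminus\{x\}$.

Infinitesimal automorphisms correspond to the parallel sections of a smooth linear connection on a vector bundle over $M$ \cite{Cap}. Parallel transport along rays from a point near $x$ therefore extends $\hat T$ smoothly across $x$. Its contact Hamiltonian is $G^{-2/n}=O(\rho^4)$, so the $1$-jet of $\hat T$ at $x$ vanishes. A nonzero Killing field cannot have this property. Hence the CR automorphism group of $M$ preserves no Riemannian metric, and it is noncompact. By Schoen's theorem \cite{Sc}, $M$ is the standard sphere.
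\end{proof}

\subsection{Blow-up analysis}
Let $M$ be as in Theorem \ref{thmC}. Suppose that $u_i\in\mathcal M_{p_i}$, with $1+\epsilon\le p_i\le p_*$ and $\max u_i\to\infty$. We pass to subsequences freely. Rescaling at a maximum and using Theorem \ref{thmL}(a), we get $p_i\to p_*$. Let $d$ be the Carnot--Carath\'eodory distance, and put
$$\e_i(y)=\big(u_i(y)/U(0)\big)^{-(p_i-1)/2},\qquad m_i(y)=\e_i(y)^{2n-2/(p_i-1)} .$$

\begin{lemma}\label{select}
There are finite sets $S_i$ of critical points of $u_i$, each containing a global maximum, with the following properties. Let $d_i$ be the minimum of $1$ and the distances between distinct points of $S_i$.
\begin{enumerate}
\item[(i)] $d(x,y)\ge\max(\e_i(x),\e_i(y))$ for distinct $x,y\in S_i$.
\item[(ii)] $d(y,S_i)\le C\e_i(y)$ for all $y\in M$.
\item[(iii)] If $y\in S_i$ and $\e_i(y)\le d_i$, then $u_i\le Cu_i(y)$ on $B(y,d_i/2)$, and the integral of $u_i^{p_i}$ over $B(y,\e_i(y)/4)$ is at least $c\,m_i(y)$.
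\end{enumerate}
\end{lemma}

\begin{proof}
Start with a global maximum. At each step, add a highest critical point $y$ among those at distance at least $\e_i(y)$ from the points already chosen. The process stops and gives (i). At the end, every critical point satisfies $d(y,S_i)<\e_i(y)$.

If (ii) failed, the usual point selection and Theorem \ref{thmL}(a) would produce a rescaling which converges to a bubble, and whose distance from $S_i$ is infinite at its own scale. The nondegenerate maximum of this bubble would give a critical point of $u_i$ violating the last inequality.

For (iii), let $y'$ maximize $u_i$ on $\overline B(y,d_i/2)$. Then $d(y,y')\le C\e_i(y')$ by (ii). If $C\e_i(y')>d_i/4$, then $\e_i(y')\ge c\,\e_i(y)$. Otherwise, Harnack's inequality on $B(y,2C\e_i(y'))$ gives $u_i(y')\le Cu_i(y)$. Harnack's inequality then gives the integral bound.
\end{proof}

\begin{lemma}\label{isolated}
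Let $x_i\in S_i$ with $\e_i(x_i)=o(d_i)$. Then $d_i\to0$. Moreover, there are no points $y_i\in S_i\setminus\{x_i\}$ with $d(x_i,y_i)=O(d_i)$ and $\e_i(y_i)\ge\e_i(x_i)$.
\end{lemma}

\begin{proof}
Write $\e_i=\e_i(x_i)$. In the chart of Lemma \ref{chart} at $x_i$, put $v_i=\e_i^{2/(p_i-1)}(\varphi u_i)\circ\delta_{\e_i}$. By (iii) and Theorem \ref{thmL}(a), $v_i\to U$ locally.

Fix a small $c_1>0$. Let $\ell_i\to\infty$ be the largest number not exceeding $c_1d_i/\e_i$ such that $v_i\le2U$ on $B_{\ell_i}$. By (ii) and Harnack's inequality, $v_i\le CU$ on $B_{4\ell_i}$. Put $r_i=\e_i\ell_i$. Proposition \ref{local} applies in the charts dilated by $r_i$, with
$$\Gamma=\lim\frac{r_i^{2n}}{\kappa\,m_i(x_i)}(\varphi u_i)\circ\delta_{r_i}.$$
We bound $\Gamma$ below using $u_i=\int G(\cdot,y)u_i(y)^{p_i}dy$. The balls $B(x_i,K\e_i)$ carry a $u_i^{p_i}$-mass of $(\kappa+o(1))m_i(x_i)$, as $i\to\infty$ and then $K\to\infty$.

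Suppose that $r_i\not\to0$. The charts converge to a chart at a point $x$ in which $f=O(\rho^{n+3})$. Green's formula gives $\Gamma=G+h$ with $h\ge0$. By Lemma \ref{mass} and Proposition \ref{PMT}, $\liminf_{\sigma\to0}\m_\sigma(\Gamma)>0$. This contradicts Proposition \ref{local}.

So $r_i\to0$. Then $f=0$, and $\Gamma=G_0+h$ with $L_0h=0$ and $h\ge0$. Proposition \ref{local} and \eqref{flux} give $h(0)\le0$, so $h\equiv0$. Thus $v_i/U\to1$ on $\de B_{\ell_i}$. By the maximality of $\ell_i$ we have $r_i=c_1d_i$ for large $i$, and hence $d_i\to0$.

Suppose that points $y_i$ as in the statement exist. Then $m_i(y_i)\ge m_i(x_i)$. By (i) and (iii), the ball $B(y_i,\e_i(y_i)/4)$ adds at least $c\,m_i(x_i)d_i^{-2n}$ to Green's formula near $x_i$. This forces $h>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
It is enough to bound $\max u$. Indeed, testing with the first eigenfunction gives $\max u^{p-1}\ge\lambda_1(L)>0$. The other bounds then follow from Harnack's inequality and subelliptic estimates.

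Suppose that a sequence $u_i$ as above exists. If $d_i\not\to0$, Lemma \ref{isolated} applies to the global maxima and gives a contradiction. So $d_i\to0$. Choose $x_i,y_i\in S_i$ at distance $d_i$, with $\e_i(x_i)\le\e_i(y_i)$. By Lemma \ref{isolated} and (i), both scales are comparable to $d_i$. By the same lemma, no sequence of points of $S_i$ at distance $O(d_i)$ from $y_i$ has scale $o(d_i)$.

Rescale $u_i$ around $x_i$ by $d_i$. By (ii) and (iii), the rescaled functions are locally bounded. They converge to a positive solution of $L_0u=u^{p_*}$ on $\H^n$ with two distinct critical points. This contradicts Theorem \ref{thmL}(a).
\end{proof}

\appendix
\section{Numerical computations}

The notation of this appendix is independent of Sections \ref{secN} and \ref{secC}. Computed decimals are rounded. The \emph{pivots} of a quadratic form in an ordered basis are the diagonal entries produced by symmetric Gaussian elimination. The form is positive definite if all of them are positive.

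\begin{lemma}\label{A1}
The form $\sum_{x\ge0}c_*(x)\phi(x)\phi(x+1)$ is positive definite on real polynomials of degree at most $4$.
\end{lemma}

\begin{proof}
Normalize $c_*$ to have total mass one. Gauss's summation formula gives
$$\sum_xc_*(x)\binom xk=\prod_{i=0}^{k-1}\frac{i^2+4.17i+4.48}{(i+1)(8.33-i)},\qquad k\le8 .$$
In the basis $\binom xj$, $0\le j\le4$, the form therefore has a rational symmetric matrix, whose upper triangle is
$$\begin{pmatrix}
1&1.03782&0.62293&0.49057&0.53903\\
&1.78367&2.44867&3.45084&6.23542\\
&&6.17764&15.58789&48.65494\\
&&&69.72602&401.5968\\
&&&&5053.962
\end{pmatrix}.$$
Its pivots are $1,\ 0.707,\ 1.19,\ 6.5,\ 2.6\cdot10^2$.
\end{proof}

From now on $(a,b)=(2,2)$. Put $N=n+4$, $x=p-2$, $y=q-2$ and
$$\xi=x+y+\frac{2xy}N,\quad\tau=x-y,\quad\eta=\frac{\xi^2-\tau^2}4,\quad\xi_0=3-\frac4N,\quad\omega(x)=\frac{(3)_x}{(n+2)_x}.$$
Then $D_{p,q}=N(\xi+\xi_0)$, and $\Phi$ ranges over the polynomials of degree at most $d$ in $\xi$ and $\tau$. Let $E$ be the expectation for the probability measure
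$$\mathsf Z^{-1}\Big(1+\frac{x+y}N\Big)\omega(x)\omega(y),\qquad\mathsf Z=\frac{(n+1)^2(n+3)}{(n-2)(n-3)(n+4)},$$
and put $\cI[\Psi]=E[\Psi/(\xi+\xi_0)]$. By Proposition \ref{second} and \eqref{Yhat}, $\cP$ is a positive multiple of $\cI[\Phi\,Y\Phi]$, where
\begin{equation}\label{Ypoly}
(x+y+N)\,Y\Phi=(x+1)(x+N)\Phi(x+1,y)-x(x+N-1)\Phi(x-1,y)+\text{sym}.
\end{equation}
For example, $Y1=2$, $Y\xi=4\xi+2$, $Y\tau=4\tau$ and $Y\eta=6\eta+(1+\frac1N)\xi$.

The quantities we need are rational combinations of the moments $\cI[\xi^k\eta^i]$. These are computed from
\begin{gather*}
\cI[\xi^{k+1}\eta^i]=E[\xi^k\eta^i]-\xi_0\,\cI[\xi^k\eta^i],\\
\sum_x\omega(x)\binom xj=\frac{n+1}{n-2}\,\frac{(3)_j}{(n-3)(n-4)\cdots(n-2-j)} .
\end{gather*}
The second formula gives each $E[\xi^k\eta^i]$ as a rational number. The only other inputs are the positive series $J_i=\cI[\eta^i]$. With $u=x+N/2$, they are given by the geometrically convergent expansion
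$$J_i=\frac1{\mathsf Z}\sum_{k\ge0}\Big(\frac{n(n+2)}4\Big)^ks_{i,k}\,s_{i,k+1},\qquad
s_{i,k}=\sum_x\omega(x)\Big(\frac{u^2}N-\frac N4\Big)^iu^{-k}.$$
Here $s_{i+1,k}=s_{i,k-2}/N-Ns_{i,k}/4$. The tails of the sums $s_{0,k}$, $k\geq0$, are bounded using $\sum_{x\ge K}\omega(x)=\omega(K)\frac{K+n+1}{n-2}$.

\begin{lemma}\label{A2}
For $n=12$, the form $\cI[\Phi\,Y\Phi]$ is positive definite on real polynomials of degree at most $4$ in $\xi$ and $\tau$.
\end{lemma}

\begin{proof}
The moments $\cI[\xi^k\eta^i]$ are as follows. The first row lists the $J_i$.
$$\begin{array}{c|lllll}
k&i=0&i=1&i=2&i=3&i=4\\\hline
0&0.3078151&0.0243431&0.124230&2.26221&242.27\\
1&0.1535085&0.103815&0.95467&38.373&\\
2&0.327852&0.589647&10.6578&1106.58&\\
3&1.067158&4.65653&182.065&&\\
4&5.28016&53.0998&5281.18&&\\
5&38.87751&922.711&&&\\
6&427.4847&27165.2&&&\\
7&7300.340&&&&\\
8&213853.0&&&&
\end{array}$$
The even and odd parts in $\tau$ are orthogonal for the form. We apply \eqref{Ypoly} to the bases below and eliminate in the order shown. The pivots are
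$$\begin{array}{ccccccccc}
1&\xi&\xi^2&\eta&\xi^3&\xi\eta&\xi^4&\xi^2\eta&\eta^2\\\hline
0.616&0.659&5.41&0.337&311&9.9&2.4\cdot10^5&4.6\cdot10^3&8\cdot10^1
\end{array}$$
and
$$\begin{array}{cccccc}
\tau&\tau\xi&\tau\xi^2&\tau\eta&\tau\xi^3&\tau\xi\eta\\\hline
0.922&5.62&305&8.6&2.1\cdot10^5&2.0\cdot10^3
\end{array}$$
All fifteen are positive.
\end{proof}

\begin{lemma}\label{A3}
Let $\phi_3(\xi)=(\xi-\frac23)(\xi-4)(\xi-12)$ and $\phi_4(\xi)=(\xi-48)\phi_3(\xi)$. Then $\cI[\Phi\,Y\Phi]<0$ for $\Phi=\phi_4(\xi)$ if $n=13$ or $14$, and for $\Phi=\phi_3(\xi)$ if $n\ge15$.
\end{lemma}

\begin{proof}
Write $\xi'=\xi+1+2y/N$ for the value of $\xi$ at $(x+1,y)$. By Lemma \ref{edges}, for $\Phi=\phi(\xi)$ we have
$$\cI[\Phi\,Y\Phi]=\frac2{\mathsf Z}\Big(\frac1{\xi_0}-\frac3{(n+2)(\xi_0+1)}\Big)\Sigma_n,\qquad\Sigma_n=\sum_{x,y\ge0}w_n(x,y)\phi(\xi)\phi(\xi'),$$
where
$$w_n=\omega(x)\omega(y)(x+1)\frac{(x+N)(N-2)}{(x+N-2)N}\,\frac{\xi_0}{\xi+\xi_0}\,\frac{h(x,y)}{h(0,0)},\qquad h=1-\frac{y+1}{N(\xi'+\xi_0)} .$$
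For $\deg\phi\le4$, the polynomial $Y\Phi$ has degree at most one in $\eta$, so only $J_0$ and $J_1$ are needed. The procedure above gives
$$\begin{array}{c|cccc}
n&J_0&J_1&\phi&\Sigma_n\\\hline
13&0.3111752&0.0196295&\phi_4&-4.6\cdot10^4\\
14&0.3138780&0.016158&\phi_4&-2.3\cdot10^5\\
15&0.3160871&0.013529&\phi_3&-93
\end{array}$$
An error of $10^{-6}$ in $J_0$ or $J_1$ would not affect these signs, or the bound $\Sigma_{15}<-90$.

Now let $n\ge15$ and $\phi=\phi_3$. Each $w_n(x,y)$ is nonincreasing in $n$. Indeed, $\de_n\log(\omega(x)\omega(y))\le-(1_{x>0}+1_{y>0})/(N-2)$, while the other factors contribute at most $1_{xy>0}/N+5/(N-2)^2$.

Put $t_n=\phi(\xi)\phi(\xi')$ and $m=x+y$. The numbers $\xi$ and $\xi'$ are nonincreasing in $n$, and $m\le\xi\le m+\frac2{19}\lfloor m^2/4\rfloor$. The critical points of $\phi$ are $2.19\ldots$ and $8.91\ldots$. We claim that $(t_n)_+\le t_{15}+C_m$ for $m\ge1$, with the following constants.
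\begin{itemize}
\item For $m=1,4,5,6$ and for $m\ge12$, $t_n$ is nonnegative and nonincreasing in $n$. So $C_m=0$.
\item For $m=2$ we have $470\le t_n\le570$. So $C_2=100$.
\item For $m=3$ we have $-255\le t_n\le0$. So $C_3=255$.
\item For $7\le m\le11$, either $t_n\le t_{15}$ or $t_n\le\max_{[4,12]}\phi^2<15700$. Also $t_{15}>-15200$, because $\xi'-\xi<2.2$. So $C_m=31000$.
\end{itemize}
For $n=15$ put $W_m=\sum_{x+y=m}\omega(x)\omega(y)$. Then
$$\sum_{x+y=m}w_{15}\le1.02\cdot\frac{3(m+2)}{2(m+3)}W_m .$$
We have $W_2<0.11$ and $W_3<0.035$. Subtracting the first seven terms from $\sum_m W_m=(16/13)^2$ gives $\sum_{m\ge7}W_m<0.001$. The term $m=0$ of $\Sigma_n$ does not depend on $n$. Therefore
$$\Sigma_n\le\Sigma_{15}+100\cdot0.135+255\cdot0.045+31000\cdot0.0016<-90+75<0.\qedhere$$
\end{proof}

\end{document}
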